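\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\sO{\mathscr O}\def\sL{\mathscr L}
\def\sW{\mathscr W}\def\bC{\mathbf C}\def\GW{\mathrm{GW}}

\title[Gopakumar-Vafa invariants of quintics]
{The Gopakumar-Vafa invariants of quintics in almost all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gopakumar-Vafa invariants $n_{g,d}$ of the quintic threefold vanish once $g$
passes a bound close to $d^2/10$. We prove an asymptotic formula for them which is
uniform from $g=\epsilon d^2$ up to this bound. It expresses $n_{g,d}$ through a
binomial coefficient and one value of a convergent series counting sheaves on
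hyperplane sections. It follows that almost all invariants below the bound are
non-zero, and that the largest one is $\varphi^{d^2/5+o(d^2)}$, where $\varphi$ is
the golden ratio.
\end{abstract}

\maketitle

\section{Introduction}

Let $Q\subset\PP^4$ be a general quintic, with hyperplane class $H$, and let
$\GW_{g,d}=\deg[\overline M_g(Q,d)]^{\rm vir}$. Removing the contributions of ghost
components and multiple covers leaves the Gopakumar-Vafa invariants $n_{g,d}$,
defined by
$$\sum_{g\ge0,\,d\ge1}\GW_{g,d}\,u^{2g-2}t^d
=\sum_{g\ge0,\,d,k\ge1}\frac{n_{g,d}}k\Bigl(2\sin\frac{ku}2\Bigr)^{2g-2}t^{kd}.$$
They vanish for $g>d^2/10+d/2+1$ \cite{LR}. A central problem is to describe them
on the region below this parabola.

Most work on this problem proceeds one genus at a time. In genus one it rests on
the hyperplane property of Li and Zinger, which Chang and Li \cite{CL} proved
algebraically by means of $p$-fields. Developments of that method have established
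the BCOV structure \cite{CGL,GJR} and the conifold gap \cite{CGYZ} in each genus,
and computations have reached genus $83$ \cite{He}. Near the parabola, wall-crossing
relates the invariants to counts of sheaves on surfaces \cite{To,FT1,LR,AFKPS}.
Their dependence on $g$ at fixed large $d$ was studied numerically in \cite{AKP},
where a nearly Gaussian profile was observed. To our knowledge, no asymptotic
formula has been proved when $g/d^2$ tends to a point of $(0,1/10)$, although almost
all pairs $(g,d)$ under the parabola lie in this regime.

We prove such a formula. For $\mu\in\ZZ/5$, let $\Omega_\mu(n)$ be the
Donaldson-Thomas invariant of rank one torsion-free sheaves on hyperplane sections
of $Q$ with Chern character
$$1-e^{-H}-\Bigl(0,\,0,\,d,\;n-\frac{d^2}{10}-\frac d2\Bigr),\qquad d\equiv\mu \pmod 5.$$
Tensoring with $\sO(1)$ shows that it does not depend on the choice of $d$. We put
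$$\nu_0=0,\quad \nu_{\pm1}=\tfrac85,\quad \nu_{\pm2}=\tfrac{12}5,\qquad
h_\mu(q)=\sum_{j\ge0}\Omega_\mu(\nu_\mu+j)\,q^j .$$
The constant terms of $h_0$, $h_{\pm1}$, $h_{\pm2}$ are $5$, $8625$, $-1218500$
(Lemma \ref{lead}). Finally, for $d\equiv\mu$ we introduce the integer
$$M=\frac{d^2}{10}+\frac d2-\nu_\mu .$$

\begin{theo}\label{main}
The series $h_\mu$ converge for $|q|<1$. Fix $\epsilon>0$. For large $d\equiv\mu$ we
have $n_{g,d}=0$ if $g>M+1$, and uniformly for $\epsilon d^2\le g\le M+1$, writing
$k=g-1$,
$$n_{g,d}=(-1)^{d+k}(M-d+5)\,\frac{2M}{M+k}\binom{M+k}{2k}
\left(h_\mu\Bigl(\frac{M-k}{M+k}\Bigr)+O(d^{-2})\right).$$
\end{theo}

\begin{coro}\label{cor}
For all but $o(d^2)$ of the genera $0\le g\le M+1$, the invariant $n_{g,d}$ is
non-zero, and with $y=g/M$,
$$\log|n_{g,d}|=M\bigl((1+y)\log(1+y)-(1-y)\log(1-y)-2y\log 2y\bigr)+O(\log d).$$
Further, with $\varphi=(1+\sqrt5)/2$,
$$\lim_{d\to\infty}\frac1{d^2}\log\max_g|n_{g,d}|=\frac15\log\varphi .$$
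\end{coro}

The $h_\mu$ are, up to powers of $q$, the series that Gaiotto, Strominger and Yin
\cite{GSY} predicted to be components of an explicit modular form; see
\cite{AFKPS,Sh}. We neither use nor prove modularity. Our method also stops short of
the range $g=o(d^2)$. In particular it does not prove the black hole growth
$\exp(cd^{3/2})$ of BPS indices predicted in \cite{KKV}.

\medskip

Here is the plan of the proof. Let
$$G_d(q)=\sum_g n_{g,d}\,(2-q-q^{-1})^{g-1}.$$
The coefficients of the lowest powers of $q$ in $G_d$ come from curves in
hyperplanes. They give the formula of Theorem \ref{main}, provided that all
coefficients of negative powers of $q$ are of size $\exp(o(d^2))$. This estimate is
the main difficulty. It expresses a large cancellation, since by Corollary \ref{cor}
it fails for the $n_{g,d}$ themselves.

We obtain it by playing stable maps against sheaves. A bound for the degree of the
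intrinsic normal cone shows that the first $d^{1.99}$ Taylor coefficients at $q=1$
are small. Wall-crossing shows that, in a degree where the coefficients set a record
in size, they decay exponentially beyond the exponents $\pm 2d^{1.95}$. The maximum
principle rules out a large Laurent polynomial with both properties.

The wall-crossing identity of Section three is not new in substance. Identities of
this kind are due to Toda \cite{To}, Feyzbakhsh and Thomas \cite{FT1}, Liu and Ruan
\cite{LR}, and Feyzbakhsh \cite[Appendix]{AFKPS}; see \cite{R3} for surfaces of
arbitrary degree. That rank zero invariants can be recovered from curve counts is a
theorem of \cite{FT3}. What we add is a quantitative inversion with almost no loss in
the degree, and its combination with the bound for stable maps.

Sections two and three set up the wall-crossing and state three estimates. Section
four deduces Theorem \ref{main} and Corollary \ref{cor} from them. The estimates are
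proved in Sections five, six and seven.

\section{Moduli of stable pairs and of tilt-stable objects}

Let $P(d,m)$ be the invariant of stable pairs on $Q$ of degree $d$ and Euler
characteristic $m$ \cite{PT}. We put $Z_d=\sum_m P(d,m)(-q)^m$ and
$Z=\sum_{d\ge0}Z_dt^d$; thus $Z_0=1$. By the GW/pairs correspondence for the quintic
\cite{PP}, together with \cite[Sect.~3]{PT},
\begin{equation}\label{gv}
Z=\exp\sum_{d,k\ge1}\frac1kG_d(q^k)t^{kd},
\end{equation}
and the $n_{g,d}$ are integers that vanish for $g\gg0$. The corresponding series
for ideal sheaves is the product of $Z$ with its own degree zero part, which lies in
$1+q\ZZ[[q]]$ \cite{Br}.

We next recall tilt stability \cite{BMT}. For $E\in D^b(Q)$ and $b\in\mathbb R$, write
$e^{-bH}\mathrm{ch}(E)=r+v_1H+v_2H^2+v_3H^3$. For $\rho>0$ the tilt slope, on the
heart obtained by tilting $\mathrm{Coh}\,Q$ at slope $b$, is $(v_2-\rho^2r/2)/v_1$. We
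call $E$ \emph{$\rho$-semistable} if it is tilt-semistable of slope zero, with $v_1>0$.
The class of $E$ and $\rho$ then determine $b$. We use three known facts.

\smallskip
(T1) A $\rho$-semistable object has $v_1^2\ge2rv_2$, that is, $v_1\ge\rho|r|$ \cite{BMT}.

(T2) If $\rho>1/2$, it also has $v_3\le\rho^2v_1/6$ \cite[Thm.~2.8]{Li}.

(T3) The $\rho$-semistable objects of class $v$ have generalized DT-invariants
$J^\rho(v)$. These are unchanged by tensoring with $\sO(1)$, are locally constant in
$\rho$ away from walls, and obey the Joyce-Song formula \cite{JS} at walls
\cite[Sect.~1 and 4]{FT2}. For $\rho\gg0$, the objects counted in rank one with
$c_1=0$ are the ideal sheaves, and those counted in rank zero are the slope
semistable pure two-dimensional sheaves.
\smallskip

For the class $(1,0,-d,-m)$ we have $-b=v_1=\sigma$, where
$\sigma=\sqrt{\rho^2+2d/5}$. Then (T1) and (T2) become
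\begin{equation}\label{bg}
d\ge0\quad\text{and}\quad m\ge-\tfrac23\sigma d .
\end{equation}

We label rank zero classes by \emph{types} $\alpha=(a,\mu,n)$, where $a\ge1$,
$\mu\in\ZZ/5a$, and $n$ is a rational number such that
$$m_\alpha(e):=n-\frac{e^2}{10a}-\frac{ae}2$$
is an integer for $e\equiv\mu\pmod{5a}$. The classes of type $\alpha$ are
$1-\exp(-aH)-(0,0,e,m_\alpha(e))$ with $e\equiv\mu$. They form one orbit under
tensoring with $\sO(1)$. At slope zero they have $v_1=a$ and $5v_3=\frac5{24}a^3-n$.

\begin{lemm}\label{zero}
For $\rho>a/2$, the invariant $J^\rho$ of a class of type $\alpha$ is a number
$\Omega(\alpha)$ independent of $\rho$. It vanishes unless $n\ge0$.
\end{lemm}

\begin{proof}
By (T1), the ranks $r_i$ of the factors on a wall satisfy $\rho\sum|r_i|\le a$. Their
sum is zero, so they all vanish, and there is no wall. Letting $\rho\to a/2$ in (T2)
gives $n\ge0$.
\end{proof}

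From now on all types have $n\ge0$. By (T3), $\Omega(1,\mu,n)=\Omega_\mu(n)$. The
following values are known \cite{GSY,AFKPS}; we include a short proof.

\begin{lemm}\label{lead}
We have $\Omega_\mu(n)=0$ for $n<\nu_\mu$. For $\mu=0,\pm1,\pm2$, the invariant
$\Omega_\mu(\nu_\mu)$ equals $5$, $3\cdot2875$, $-2\cdot609250$ respectively.
\end{lemm}

\begin{proof}
Take $e\in\{0,1,2\}$ and $n\le\nu_e$, so that $m_\alpha(e)\le1$. Let $F$ be a sheaf of
this class on a hyperplane section $Y$. The surface $Y$ is normal, with
$\omega_Y=\sO_Y(1)$, and $\chi(F)=5-m_\alpha(e)\ge4$. Unless $F=\sO_Y$ we have
$h^0(F)=0$, hence $h^0(F^\vee(1))\ge4$. The restriction of $F^\vee(1)$ to a general
plane section has degree at most $7$, and so has at most three independent
sections. Therefore $h^0(F^\vee)>0$.

Thus $F$ is the ideal of a subscheme $C\subset Y$ of degree $e$ with
$\chi(\sO_C)=m_\alpha(e)$. This forces $n=\nu_e$, and $C$ is empty, a line, or a plane
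conic. We have $\mathrm{Hom}(F,\sO_Y)=\mathbb C$ and
$\mathrm{Ext}^1_Y(F,\sO_Y)=H^1(F(1))^\vee=0$, so the moduli space is the scheme of
pairs $C\subset Y$. By \cite{Ka} it is $\PP^4$, or $2875$ copies of $\PP^2$, or
$609250$ copies of $\PP^1$. The sheaves with the least $n$ in any residue class are
reflexive, and dualizing them gives the cases $\mu=-1,-2$.
\end{proof}

\section{The decomposition of stable pair invariants}

\begin{defi}\label{chain}
A \emph{chain} from $(d,m)$ above $\rho_0$ consists of integer pairs
$(d,m)=(d_0,m_0),\dots,(d_k,m_k)$, with $k\ge0$ and $d_0>\dots>d_k\ge0$, and of types
$\alpha_j=(a_j,e_j\bmod 5a_j,n_j)$, where $e_j=d_{j-1}-d_j$, such that for
$1\le j\le k$:
\begin{enumerate}
\item $m_{j-1}-m_j+a_jd_j=m_{\alpha_j}(e_j)$;
\item $\sigma_j:=\frac{e_j}{5a_j}-\frac{a_j}2$ equals $\sqrt{\rho_j^2+2d_j/5}$, where
$\rho_0<\rho_1\le\dots\le\rho_k$;
\item $m_j\ge-\frac23\sigma_jd_j$.
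\end{enumerate}
We put $\chi_j=\chi(\sO_Q(a_j))-a_je_j-m_{\alpha_j}(e_j)-a_jd_j$.
\end{defi}

Note that $e_j\ge5a_j\rho_j$.

\begin{prop}\label{wall}
Suppose that $\rho_0>1/2$, $\rho_0^2>d/20$ and $m<-\frac23d\sqrt{\rho_0^2+2d/5}$. Then
\begin{equation}\label{rel}
\sum_{\rm chains}\frac1c\,\prod_{j=1}^k\bigl((-1)^{\chi_j}\chi_j\,\Omega(\alpha_j)\bigr)
\cdot P(d_k,m_k)=0 .
\end{equation}
The sum is over the chains from $(d,m)$ above $\rho_0$, and $c$ is a positive integer
depending on the chain, equal to $1$ when $k\le1$.
\end{prop}

\begin{proof}
Consider a wall $\rho>\rho_0$ for $(1,0,-d,-m)$. By (T1), the ranks of the factors
satisfy $\rho\sum|r_i|\le\sigma<3\rho$. Hence one factor has rank one, and the others
have rank zero and $a\le\sigma-\rho<2\rho$. Lemma \ref{zero} applies to the latter.

Subtract a rank zero class with data $(\alpha_1,e_1)$ and tensor with $\sO(a_1)$. The
result is $(1,0,-d_1,-m_1)$, with $m_1$ as in (1). Having slope zero on the wall means
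that (2) holds with $\rho_1=\rho$. The Euler pairing of the rank one factor with the
rank zero factor is $\chi_1$.

In the Hall algebra, let $\delta^\pm$ count the rank one objects that are semistable
just above and just below the wall, and let $\delta^0$ count the semistable rank zero
objects of slope zero. Harder-Narasimhan filtrations give
$\delta^0*\delta^+=\delta^-*\delta^0$. So the Joyce-Song formula reads
\begin{equation}\label{js}
J^{\rho-}(d,m)=\sum_{l\ge0}\frac1{l!}\sum\;\prod_{j=1}^l
\bigl((-1)^{\chi_j}\chi_j\,\Omega(\alpha_j)\bigr)\,J^{\rho+}(d_l,m_l),
\end{equation}
where the inner sum is over $l$ steps as above, all with $\rho_j=\rho$.

The coefficients in \eqref{js} depend on $m$ and $m_l$ only through the differences
$m_{j-1}-m_j$. We may therefore divide all generating series in $m$ by the degree
zero series. This preserves \eqref{js} and the vanishing given by \eqref{bg}, and
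turns the invariants at $\rho\gg0$ into $P(d,m)$. The inequality (T2) is linear in
the class, so (3) holds at each step of a non-zero term.

Starting just above $\rho_0$, we now apply \eqref{js} at each successive wall. The
process ends because the degree drops at each step. It expresses the invariant just
above $\rho_0$ as the left side of \eqref{rel}, and this invariant is zero by
\eqref{bg}.
\end{proof}

If $\rho_0^2+2d/5=(d/5+2)^2$ then $5\rho_0>d$, and only the chain with $k=0$ exists.
Hence
\begin{equation}\label{order}
P(d,m)=0\quad\text{for}\quad m<-\tfrac2{15}d^2-\tfrac43d .
\end{equation}

Let $K$ be the genus zero factor of \eqref{gv}, and write $Z/K=\sum_dL_d(q)t^d$. The
coefficients of $K^{\pm1}$ are power series in $q$. By \eqref{gv} and \eqref{order},
$L_d$ is a Laurent polynomial, invariant under $q\mapsto q^{-1}$, with exponents in
$[-2d^2,2d^2]$. We let $|L_d|$ be the sum of the absolute values of its coefficients,
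and put
$$W(d)=\max_{0\le e\le d}\log|L_e| .$$

We can now state the three estimates.

\begin{prop}\label{prop1}
There is a constant $C$ such that $|\GW_{g,d}|\le(g+d+1)^{C(g+d)}$ for all $g\ge0$ and
$d\ge1$.
\end{prop}

By its genus zero case, the coefficient of $t^eq^j$ in $K^{\pm1}$ is at most
$(e+j+2)^{Ce}$ in absolute value. (Here and below $C$ may change from line to line.)
Consequently
\begin{equation}\label{PW}
|P(d,m)|\le e^{W(d)}\,(d+|m|+2)^{Cd}.
\end{equation}

\begin{prop}\label{prop2}
Let $\theta>0$, let $N$ be large in terms of $\theta$, and let $\lambda\ge\theta$. Put
$w(x)=\lambda x^2\log(N+2)/\log(x+2)$, and suppose that $W(d)\le w(d)$ for all $d\le N$.
Then
\begin{enumerate}
\item $|\Omega_\mu(n)|\le\exp(\lambda N^2)$ for $n\le N^2/20$;
\item $|P(d,m)|\le\exp(\lambda N^2-\theta|m|/30)$ for $d\le N$ and $m\le-2N^{1.95}$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop3}
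We have $W(d)=o(d^2)$, and the series $h_\mu$ converge for $|q|<1$.
\end{prop}

\section{Contribution from the hyperplane sections}

In this section we assume Propositions \ref{prop1} and \ref{prop3}. Fix $0<x<1$. For
a Laurent series we put $\|\sum f_mq^m\|=\sum|f_m|x^m$; this norm is
submultiplicative. Constants may depend on $x$. We write $\gamma_d=d^2/10+d/2$ and
$\omega_j=\Omega_\mu(\nu_\mu+j)$, where $d\equiv\mu$, and define
$$A_d(q)=(-1)^d\sum_{j\ge0}(M-d+5-j)\,\omega_j\,q^{j-M}.$$

\begin{lemm}\label{approx}
For large $d$ we have $\|G_d-A_d\|\le x^{-M+d/30}$.
\end{lemm}

\begin{proof}
By \eqref{order}, \eqref{PW} and Proposition \ref{prop3}, we have
$\|Z_e\|\le Cx^{-3e^2/20}$ for all $e$. For the same reasons, the parts of $Z_d$ and of
$A_d$ with exponents $m\ge-d^2/12$ have norm at most $x^{-d^2/11}$ when $d$ is large.

For $m<-d^2/12$ we apply Proposition \ref{wall} with $\rho_0^2+2d/5=d^2/64$. Each step
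has $e_j\ge\frac35a_jd$. So a chain with $k>0$ has $k=1$, $a_1=1$ and $d_1\le2d/5$. A
non-zero term with $d_1=0$ has $m_1=0$ and $\chi_1=5-d-m$, and its contribution to
$Z_d$ is the $q^m$-term of $A_d$. The terms with a given $d_1\ge1$ contribute a series
of norm at most
$$Cd^2x^{-\gamma_{d-d_1}-d_1}\|Z_{d_1}\|
\le Cd^2x^{-\gamma_d+d_1(d/5-d_1/4-1/2)}\le Cd^2x^{-\gamma_d+d/11}.$$
Thus $\|Z_d-A_d\|\le x^{-\gamma_d+d/20}$ for large $d$, and
$\|Z_d\|\le Cd^2x^{-\gamma_d}$ for all $d\ge1$.

Write $\log Z=\sum F_dt^d$. Then $F_d=Z_d-\sum_{0<e<d}\frac edF_eZ_{d-e}$, and
$\gamma_d-\gamma_e-\gamma_{d-e}\ge(d-1)/5$. Induction on $d$ gives
$\|F_d\|\le Cd^2x^{-\gamma_d}$, and then
$\|F_d-Z_d\|\le Cd^5x^{-\gamma_d+(d-1)/5}$.

Finally, by M\"obius inversion of \eqref{gv}, $G_d-F_d$ is a combination of the series
$F_{d/l}(q^l)$, $l\ge2$, with coefficients of absolute value at most one. The bound
\eqref{order} on the lowest exponent also holds for $F_e$. So each of these series
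has norm at most $Cd^2x^{-d^2/15-4d/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $c_m$ be the coefficient of $q^{-m}$ in $G_d$; it is an integer. For $m>M$, Lemma
\ref{approx} gives $|c_m|<1$, so $c_m=0$. For $m\ge1$ we have the Chebyshev expansion
$$q^m+q^{-m}=\sum_{k=0}^mT_k(m)(q+q^{-1}-2)^k,\qquad
T_k(m)=\frac{2m}{m+k}\binom{m+k}{2k}.$$
We set $T_k(m)=0$ for $m<k$. It follows that for $k=g-1\ge1$,
\begin{equation}\label{cheb}
(-1)^kn_{g,d}=\sum_{m=k}^Mc_mT_k(m).
\end{equation}
In particular $n_{g,d}=0$ for $k>M$.

We may assume $\epsilon<1$. Let $\epsilon d^2\le g\le M+1$, and put $z=(M-k)/(M+k)$ and
$x=1-\epsilon$. Then $z\le x$ for large $d$. For $k\le m\le M$ the ratio
$$\frac{T_k(m-1)}{T_k(m)}=\frac{m-1}m\cdot\frac{m-k}{m+k-1}$$
lies in $[0,z]$ and differs from $z$ by $O((M-m+1)/M)$. Hence for all $j\ge0$,
$$\frac{T_k(M-j)}{T_k(M)}\le x^j\quad\text{and}\quad
\frac{T_k(M-j)}{T_k(M)}=z^j+O(j^2x^{j}/M).$$
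By the first estimate and Lemma \ref{approx}, replacing $G_d$ by $A_d$ in \eqref{cheb}
changes the sum by at most $x^{d/30}T_k(M)$. By the second, and because
$\sum j^3|\omega_j|x^j$ converges, the sum for $A_d$ is
$(-1)^d(M-d+5)T_k(M)\bigl(h_\mu(z)+O(1/M)\bigr)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By Lemma \ref{lead}, the zeros of $h_\mu$ in $[0,1)$ are isolated. The first assertion
thus follows from Theorem \ref{main} and Stirling's formula. The function of $y$ in
that assertion has its maximum $2\log\varphi$ at $y=1/\sqrt5$. This gives the lower
bound for $\max_g|n_{g,d}|$.

Letting $x\to1$ in Lemma \ref{approx} shows that $\sum_{m\ge1}|c_m|\le\exp(o(d^2))$.
Also $\sum_kT_k(m)=\varphi^{2m}+\varphi^{-2m}$. So \eqref{cheb} gives the upper bound
for $g\ge2$. The genera $0$ and $1$ are covered by Proposition \ref{prop1}.
\end{proof}

\section{Bounding the virtual cycle via compactifications}

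We prove Proposition \ref{prop1}. The idea is to bound $|\GW_{g,d}|$ by the degree of a
compactified cone, and to estimate that degree in one chart of dimension $O(g+d)$.
The chart is the rigidification used by Fulton and Pandharipande \cite{FP}.

We put $\ell=g+d+1$. Constants, among them $b$ and all $c_i$, are independent of $g$
and $d$. Positivity on stacks is tested on finite covers by projective schemes. For
divisor classes, $\Xi\le\Xi'$ means that $\Xi'-\Xi$ is pseudo-effective. Schur
polynomials of a nef bundle are non-negative against products of nef classes
\cite[Thm.~2.5]{DPS}. So its $i$-th Chern and Segre classes lie numerically between $0$
and the $i$-th power of its first Chern class.

We embed $Q$ in $\PP=\PP^r$ by cubics, so that it is cut out by quadrics. In this
section $\sO(1)$ is the hyperplane bundle of $\PP$. Let $(\pi,f)$ be the universal
family over $\mathcal M=\overline M_g(Q,d)$, and let $\sL=f^*\sO(1)$. For $k\ge1$, the
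bundle $\sL^{-k}$ has no sections on fibers, so $R_k=R^1\pi_*\sL^{-k}$ is locally free.
Its dual $\pi_*(\omega_\pi\otimes\sL^k)$ is nef. Indeed, on a family over a smooth
complete curve it is $\pi_*\omega_\pi(D)$ for a general $D\in|\sL^k|$, and this is nef
because the pair is semi-log canonical over a dense open subset of the base
\cite{Fu}.

The Koszul complex gives inclusions of subbundles
$T_Q\subset T_\PP|_Q\subset\sO(2)^{c_1}$. We fix $b\ge3$ such that $\sO(2)^{c_1}/T_Q$ is a
subbundle of a sum of copies of $\sO(b-1)$, and form the exact sequence
$$0\to\mathscr K\to\mathscr T:=T_Q(-b)\otimes H^0(\PP,\sO(b))\to T_Q\to0 .$$
Then $R\pi_*f^*T_Q=[E_0\to E_1]$, with $E_0=R^1\pi_*f^*\mathscr K$ and
$E_1=R^1\pi_*f^*\mathscr T$. By the choice of $b$, $E_1$ is a subbundle of
$R_{b-2}^{\oplus c_2}$, so $E_1^\vee$ is nef. The obstruction theory gives a cone
$\bC\subset E_1$ of pure dimension $p=\operatorname{rank}E_1=O(\ell)$, with
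$\GW_{g,d}=\deg0^![\bC]$ \cite{BF}.

Let $\xi$ be the divisor at infinity of the projective completion of $E_1$. It is nef,
and the zero section has class $\sum_ic_i(E_1)\xi^{p-i}$. Up to degree two,
$\mathrm{ch}(\mathscr T)$ is a rational combination of $\mathrm{ch}\,\sO(-k)$, $k=1,2,3$. By
Riemann-Roch, $c_1(E_1^\vee)$ is the same combination of the $c_1(R_k^\vee)$. Therefore
\begin{equation}\label{nef}
|\GW_{g,d}|\le C^\ell\int_{[\overline\bC]}\Xi^{\,p},\qquad
\Xi=\xi+\sum_{k=1}^3c_1(R_k^\vee).
\end{equation}

Let $B=\overline M_{g,3d}$, and let $\Sigma$ be the divisor of markings on its universal
curve. We call a bundle on $B$ \emph{standard} if it is a sum of boundedly many of the
bundles $\pi_*(\sO(k\Sigma)|_{b\Sigma})$ and $R'_k=R^1\pi_*\sO(-k\Sigma)$, with $k\ge1$
bounded. A standard bundle $\sW$ has rank $O(\ell)$. It is filtered by bounded powers of
the cotangent lines and copies of the dual Hodge bundle. So $\sW$ and $\sW^\vee$ become
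nef after twisting by the nef class $\Theta=c_3(\lambda_1+\sum\psi_i)$, where $\lambda_1$ is
the Hodge class.

Let $\xi_\sW$ be the divisor at infinity of the projective completion of $\sW$. For an
integral locally closed substack $X\subset\sW$ we define
$$\deg X=\int_{\overline X}(\xi_\sW+\Theta)^{\dim X},$$
and extend this linearly to cycles. We call a $B$-morphism $\Phi:X\to\sW'$ to a standard
bundle \emph{polynomial} if it extends to a section of $\sW'(c\,\xi_\sW)$ over
$\overline X$, with $c$ bounded.

\begin{lemm}\label{deg}
We have $\deg\sW\le\ell^{C\ell}$. If $\Phi$ is polynomial, then the closure of its image,
and the normal cone to $\Phi^{-1}(0)$ in $X$ (as a cycle in $\sW\oplus\sW'$), have degree
at most $C^\ell\deg X$.
\end{lemm}

\begin{proof}
The number $\deg\sW$ is the top Segre number of the nef bundle
$(\sW^\vee\oplus\sO)(\Theta)$. So it is at most $\int_B(C\ell\,\Theta)^{\dim B}$. The Wronskian
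gives $\lambda_1\le\binom{g+1}2\psi_1$. Each integral of a monomial in the $\psi_i$ over
$\overline M_{g,n}$ is at most $(3/2)^{n}(6g+2n-5)!!$ \cite[Prop.~1.2]{Ag}. This proves the
first claim.

On a resolution of the graph of $\Phi$ we have $\xi_{\sW'}\le c\,\xi_\sW$. The fibers of
$\Phi$ lie in fibers of $\sW\to B$, so they have $\xi_\sW$-degree at least one. This
bounds the degree of the image, and likewise that of the graph. The closure of the
normal cone is part of the limit of the closures of the graphs of $t\Phi$ as
$t\to\infty$. That limit is an effective cycle with the same degree as the graph.
\end{proof}

We now construct the chart. Let $y_0,\dots,y_r$ be coordinates on $\PP$, with $y_0$
general, and let $Y=Q\cap(y_0=0)$. Let $U$ be the stack of stable maps for which
$f^*y_0$ vanishes simply at $3d$ ordered smooth points and nowhere else. The morphism
$U\to\mathcal M$ is \'etale, and by Bertini's theorem its image meets the support of
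every component of $\bC$. The pointed domains are stable, so $U$ maps to $B$. On $U$ we
have $\sL=\sO(\Sigma)$.

Put $V=\pi_*(\sO(\Sigma)|_{b\Sigma})^{\oplus r}$ and $F=(R'_{b-1})^{\oplus r}$, and let
$\zeta:V\to F$ be the connecting map. Then $\zeta^{-1}(0)$ is the stack of $r$-tuples $s$
of sections of $\sO(\Sigma)$. Let $J\subset V$ be the locus of jets for which $(1,s)$
vanishes nowhere on $b\Sigma$ and satisfies the quadrics defining $Q$. It is smooth over
$B$, since $Y$ is smooth. A section of $\sO(2\Sigma)$ vanishing on $b\Sigma$ is zero.
Hence $U=J\cap\zeta^{-1}(0)$.

\begin{lemm}\label{cone}
The cycle $[\bC|_U]$ in $\sW:=V\oplus(R'_{b-2})^{\oplus c_2}$ has degree at most
$\ell^{C\ell}$.
\end{lemm}

\begin{proof}
Choose a surjection $\sO(-c_4)^{\oplus c_5}\to\mathscr K$, and put
$G=(R'_{c_4})^{\oplus c_5}$. Over $U$ the bundle $G$ surjects onto $E_0$. The stack $J$ is
open in the zero locus of a polynomial map on $V$. Thus Lemma \ref{deg} gives the bound
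$\ell^{C\ell}$, first for the degree of $J\times_BG$, and then for that of
$C_{U/J}\times_BG$, where $C_{U/J}\subset F|_U$ is the normal cone.

The logarithmic tangent bundle of $\PP$ along $y_0=0$ is $\sO(1)^{\oplus r}$. The
obstruction to extending a map to $Q$ with a prescribed point of $J$ lies in the
subbundle
$$E'=R^1\pi_*f^*\bigl(T_Q(-\log Y)(-b)\bigr)\subset F|_U .$$
Its image in $F$ is the obstruction for the map to $\PP$, which is given by $\zeta$. Since
$J$ is smooth over the stack of prestable curves, $C_{U/J}$ is the pullback of the
intrinsic normal cone under $E'\to[E_1/E_0]$. This map is surjective, because
$T_Q(-\log Y)(-b)\to T_Q$ is an isomorphism away from $Y$. It lifts to $E_1$ by
$v\mapsto v\otimes y_0^b$.

It follows that addition defines a smooth surjection $C_{U/J}\times_BG\to\bC|_U$ whose
fibers are affine spaces. It matches components and their multiplicities. As a map
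to $\sW$, it is induced by multiplication with polynomials of bounded degree in
$(1,s)$. It is therefore polynomial, since on the closure of $\zeta^{-1}(0)$ the tuple $s$
extends to sections of $\sO(\Sigma)$ twisted by the divisor at infinity. Lemma \ref{deg}
completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop1}]
Take a component of $\bC|_U$. Let $\Gamma$ be a smooth projective variety mapping
generically finitely, and compatibly, onto its closure in the completion of $\sW$ and
onto the corresponding component of $\overline\bC$. We claim that on $\Gamma$,
\begin{equation}\label{height}
\Xi\le C\ell\,(\xi_\sW+\Theta).
\end{equation}

We work over the local ring of a prime divisor of $\Gamma$, after a finite extension if
necessary. Let $\varpi$ be a uniformizer and $h$ the order of $\xi_\sW$. Then $\varpi^hs$
extends to sections of $\sO(\Sigma)$ on the family of stable pointed curves. The family
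of \emph{pointed} stable maps contracts onto this family, and also onto the family of
unpointed stable maps. Both contractions push the relative dualizing sheaf forward to
the relative dualizing sheaf.

As $\sL$ is generated by the $y_i$, its generic identification with $\sO(\Sigma)$ extends
to a map from $\sL$ to the pullback of $\varpi^{-h}\sO(\Sigma)$. Hence
$R_k^\vee\subset\varpi^{-kh}(R'_k)^\vee$, and dually $R'_k\subset\varpi^{-kh}R_k$. The second
inclusion gives $\xi\le(b-1)\xi_\sW$. The first gives
$$c_1(R_k^\vee)\le c_1((R_k')^\vee)+C\ell\,\xi_\sW\le C\ell\,(\xi_\sW+\Theta).$$
This proves \eqref{height}. Both of its sides are nef, so \eqref{nef} and Lemma
\ref{cone} give the Proposition.
\end{proof}

\section{Proof of Proposition \ref{prop2}}

We keep the notation of the Proposition, and put $S=N^{0.95}$ and $A=N^{0.05}$. The
function $w$ is increasing. It satisfies $w(x)\ge\lambda x^2$ for $x\le N$, and
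$t^2w(x)\le w(tx)\le t\,w(x)$ for $0\le t\le1$.

We will apply Proposition \ref{wall} to pairs $(d,m)$ with
\begin{equation}\label{range}
d\le N,\qquad S/2\le s:=-m/d\le N,\qquad \rho_0=\tfrac43s .
\end{equation}
Its hypotheses then hold. In any chain, both $a_j$ and $\sigma_j-\rho_j$ are at most
$N/(5\rho_j)\le0.3A$. Writing $r_j=e_j/(5a_j)$, we get
\begin{equation}\label{kin}
e_j\ge5s\ge S,\qquad \rho_j\le r_j,\qquad r_j+a_j\le\rho_j+A .
\end{equation}
All $m_j$ and $\chi_j$ are $O(N^2)$. So there are at most $N^{Ck}$ chains of length $k$,
and each has a coefficient of size at most $N^{Ck}$ in \eqref{rel}.

Let $\alpha=(a,\mu,n)$ be a type with $a\le A$, and let $s\ge S/2$. The positive root of
$m_\alpha(D)+sD=0$ is
$$D_\alpha(s)=5a\bigl(s-\tfrac a2+\tau_\alpha(s)\bigr),\qquad
\tau_\alpha(s)=\sqrt{(s-\tfrac a2)^2+\tfrac{2n}{5a}} .$$
We have $(\log D_\alpha)'=1/\tau_\alpha$ and $\tau_\alpha\le D_\alpha/(5a)$, and $\tau_\alpha$ is
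increasing.

For a chain with $k\ge1$ as in \eqref{range}, we put
$$e_{k+1}=D_{k+1}=d_k,\qquad D_j=\max(e_j,D_{\alpha_j}(s))\ \ (j\le k),\qquad
\Pi=\sum_{1\le i<j\le k+1}e_ie_j .$$
Thus $d^2=\sum e_j^2+2\Pi$. The next Lemma gives a gain whenever a chain really splits
the degree.

\begin{lemm}\label{split}
We have $\sum D_j^2\le d^2-0.6\,\Pi$. If $\Psi\ge1$ and $\Psi d\le2N$, then
$$\sum_{j=1}^{k+1}w(\Psi D_j)\le w(\Psi d)-\lambda\Pi/5 .$$
\end{lemm}

\begin{proof}
For $j\le k$ let $\beta_j=m_{\alpha_j}(e_j)+se_j$, and let $I=\{j:\beta_j>0\}$. For
$j\notin I$ we have $D_j=e_j$. For $j\in I$ we have $D_j>e_j$, and
\begin{equation}\label{beta}
\beta_j=(D_j-e_j)\Bigl(\frac{D_j+e_j}{10a_j}+\frac{a_j}2-s\Bigr)
\ge(D_j^2-e_j^2)\,\frac{\rho_j-s}{2e_j}.
\end{equation}
From $n_i\ge0$, Definition \ref{chain}(3) and \eqref{kin} we obtain
$$\beta_i\ge-\tfrac23(\rho_i-s)e_i,\qquad m_j+sd_j\ge-\tfrac23(\rho_j-s)d_j .$$
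Since $m+sd=0$, summing Definition \ref{chain}(1) gives
$$\sum_{i\le j}\beta_i=-(m_j+sd_j)+\sum_{i\le j}a_id_i .$$
Here $a_id_i\le Ae_i$ for $i<j$, and $a_jd_j\le Ad_j$. As $\rho_i\le\rho_j$ for $i<j$, we
conclude that
$$\beta_j\le\tfrac23(\rho_j-s)f_j+A(d-e_j),\qquad\text{where}\quad
f_j=\sum_{i>j}e_i+\sum_{i<j,\ i\notin I}e_i .$$
Each product $e_ie_j$ occurs at most once in $\sum_{j\in I}e_jf_j$, so this sum is at most
$\Pi$. Also $\rho_j-s\ge S/6$. Thus \eqref{beta} yields
$$\sum_j(D_j^2-e_j^2)\le\bigl(\tfrac43+24A/S\bigr)\Pi\le1.4\,\Pi ,$$
which is the first claim.

Let $e_o$ be the largest of the $e_j$; then $\sum_{j\ne o}e_j^2\le\Pi$. With $x_j=\Psi D_j$,
$x=\Psi d$ and $\Pi'=\Psi^2\Pi$, we therefore have
$$\sum_jx_j^2\le x^2-0.6\,\Pi',\qquad \sum_{j\ne o}x_j^2\le2.4\,\Pi',\qquad x^2-x_o^2\le3\Pi'.$$
Write $w(x_j)=\lambda'x_j^2(1+\delta_j)$, where $\lambda'=w(x)/x^2\ge0.99\lambda$. If
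$x_j\ge N^{0.9}$, then
$$\delta_j\le\frac{\log(x/x_j)}{0.9\log N}\le0.12 .$$
So these indices, apart from $o$, contribute at most $0.29\,\Pi'$ to $\sum x_j^2\delta_j$. The
index $o$ contributes $O(\Pi'/\log N)$, because $x_o^2\log(x/x_o)\le(x^2-x_o^2)/2$. Only
$x_{k+1}$ can be less than $N^{0.9}$. In that case it contributes $O(N^{-0.05}\Pi'\log N)$,
because $\Pi\ge Sd_k$. Adding these up proves the second claim.
\end{proof}

We want to solve \eqref{rel} for $\Omega(\alpha)$ at a pair $(d,m)$ with $s$ near $S$. The
obstacle is that \eqref{rel} has a term with $\Pi=0$ for each $a$, and Lemma \ref{split}
gives no gain for these. We separate them by letting $s$ depend on $\alpha$. For
$a\le A$ we define
$$\Psi(s)=\exp\bigl(8(s/S-1)^2\bigr),\qquad
E(\alpha)=\min_{S/2\le s\le2S}\Psi(s)D_\alpha(s).$$
Note that $S\le E(\alpha)\le D_\alpha(S)$.

\begin{lemm}\label{inv}
If $a\le A$ and $E(\alpha)\le N$, then $|\Omega(\alpha)|\le\exp w(E(\alpha))$.
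\end{lemm}

\begin{proof}
There are finitely many such types, and we use induction on $E=E(\alpha)$. Put
$\phi_\alpha=\log(\Psi D_\alpha)$. On $[S/2,2S]$ we have $0<\phi_\alpha''\le16/S^2$. The minimum
is attained at the interior point $s_*$ with $S-s_*=S^2/(16\tau_\alpha(s_*))$. Since
$0.49S\le\tau_\alpha(s_*)\le N/5$, we have
$$5S^2/(16N)\le S-s_*\le0.13S .$$
As $D_\alpha'\ge5a$, there is an $s\in[s_*,s_*+1]$ such that $d=D_\alpha(s)$ is an integer
congruent to $\mu$ modulo $5a$. We put $m=m_\alpha(d)=-sd$. Then
\begin{equation}\label{round}
\Psi(s)d\le E\exp(8/S^2),\qquad |\phi_\alpha'(s)|\le16/S^2,\qquad
\log\Psi(s)\ge N^{-0.1}/2 .
\end{equation}
In particular $d\le E':=E\exp(-N^{-0.1}/40)$, and \eqref{range} holds. We also have
\begin{equation}\label{gap}
w(E')\le w(E)-\theta N^{1.8}/50 .
\end{equation}

Consider \eqref{rel} for $(d,m)$. Since $d\ge10a(s-a/2)$, it contains the chain with
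$k=1$, $\alpha_1=\alpha$ and $(d_1,m_1)=(0,0)$. The term of this chain is
$\pm\chi_1\Omega(\alpha)$, with $\chi_1\ge(s-a)d\ge1$. We divide the other terms into three
groups, and show that each group contributes at most $\frac13\exp w(E)$.

The first group is the single term $P(d,m)$. By \eqref{PW} it is at most
$N^{CN}\exp w(E')$, and \eqref{gap} applies.

The second group consists of the other non-zero terms with $k=1$ and $d_1=0$. Such a
term has a type $\alpha'$ with $a'\ne a$ and $D_{\alpha'}(s)=d$. At $s$ we have
$\tau_\alpha=d/(5a)-s+a/2$, and similarly for $\alpha'$. Hence
$|\tau_\alpha-\tau_{\alpha'}|\ge d/(10aa')$, while $\tau_\alpha\tau_{\alpha'}\le d^2/(25aa')$. Therefore
$$|\phi_{\alpha'}'(s)-\phi_\alpha'(s)|=\Bigl|\frac1{\tau_{\alpha'}}-\frac1{\tau_\alpha}\Bigr|\ge\frac2N ,$$
and $|\phi'_{\alpha'}(s)|\ge1/N$ by \eqref{round}. Moving $s$ by $S^2/(16N)$ in the direction
of descent lowers $\phi_{\alpha'}$ by at least $N^{-0.1}/32$. As
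$\phi_{\alpha'}(s)=\phi_\alpha(s)$, this gives $E(\alpha')\le E'$. The induction hypothesis and
\eqref{gap} now apply.

The third group consists of the chains with $\Pi>0$. For these,
$\Pi\ge e_1(d-e_1)\ge S(k+d_k)/2$. By definition $E(\alpha_j)\le\Psi(s)D_j$, and this is less
than $E$ by Lemma \ref{split} and \eqref{round}. Also
$w(\Psi(s)d)\le w(E)+17\lambda N^{0.1}$. By the induction hypothesis, \eqref{PW} and Lemma
\ref{split}, the term is at most
$$N^{C(k+d_k)}\exp\bigl(w(E)+17\lambda N^{0.1}-\lambda S(k+d_k)/10\bigr).$$
Summing over the chains gives less than $\frac13\exp w(E)$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
If $a=1$ and $n\le N^2/20$, then $E(\alpha)\le D_\alpha(S)\le10S+\sqrt{10n}\le N$. So (1) follows
from Lemma \ref{inv}.

For (2) we may assume $P(d,m)\ne0$. Then $s=-m/d\ge2S$, and $s\le d/2$ by \eqref{order}.
We express $P(d,m)$ through the chains with $k\ge1$ in \eqref{rel}. Since
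$\tau_{\alpha_j}(s)\le d/5$, we have
$$E(\alpha_j)\le D_{\alpha_j}(S)\le D_j\exp(-5(s-S)/d)\le(1-s/d)D_j .$$
By Lemmas \ref{split} and \ref{inv} and by \eqref{PW}, the term of a chain is at most
$$N^{CN}\exp\Bigl(w(d)-\frac{\lambda\Pi}5-\frac{\lambda s}d\sum_{j\le k}e_j^2\Bigr).$$
If $d_k\ge d/2$, then $\Pi\ge e_1d_k\ge sd$. Otherwise $2\Pi+\sum_{j\le k}e_j^2\ge d^2/4$. In
both cases the exponent is at most $w(d)-\lambda sd/20$, and hence at most
$\lambda N^2-\theta|m|/20$. Since $|m|\ge N^{1.95}$, summing over the chains proves (2).
\end{proof}

\section{Proof of Proposition \ref{prop3}}

We first translate Proposition \ref{prop1} into a statement on $L_d$.

\begin{lemm}\label{taylor}
The coefficient of $u^j$ in $L_d(e^{iu})$ is at most $(j+d+1)^{C(j+d)}$ in absolute value.
\end{lemm}

\begin{proof}
By \eqref{gv}, after the substitution $q=e^{iu}$,
$$\log(Z/K)=\sum_{g,d}\GW_{g,d}\,u^{2g-2}t^d
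-\sum_{d,k}\frac{n_{0,d}}k\Bigl(2\sin\frac{ku}2\Bigr)^{-2}t^{kd}.$$
This series has no negative powers of $u$. By Proposition \ref{prop1}, its coefficients
satisfy a bound of the stated form. The coefficient of $u^jt^d$ in its exponential is a
combination, with coefficients at most one, of at most $C^{j+d}$ products of these. The
indices in each product add up to $(j,d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop3}]
Suppose that, for some $0<\theta<1$, we have $W(d)\ge\theta d^2$ for infinitely many $d$. For
such a $d$, choose $N\in[1,d]$ maximizing $W(N)\log(N+2)/N^2$. The maximum is at least
$\theta\log(d+2)$. So $N\to\infty$ with $d$, and $\lambda:=W(N)/N^2\ge\theta$. By maximality,
the hypothesis of Proposition \ref{prop2} holds. Also $W(N-1)<W(N)$, so
$|L_N|=\exp(\lambda N^2)$.

Let $m\le-2N^{1.95}$. The coefficient of $q^m$ in $L_N$ is a sum of products of invariants
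$\pm P(e,m')$, with $e\le N$ and $m'\le m$, and coefficients of $K^{-1}$. By Proposition
\ref{prop2}(2) it is at most $N^{CN}\exp(\lambda N^2-\theta|m|/30)$. By symmetry the same
holds for $m\ge2N^{1.95}$. Put $\eta=\theta/30$ and $\Phi(u)=L_N(e^{iu})$. Then for large $N$,
$$|\Phi(u)|\le\mathsf B:=\exp(\lambda N^2+N^{1.95})\qquad\text{when }|\operatorname{Im}u|\le\eta .$$

Let $p=\lfloor N^{1.99}\rfloor$. By Lemma \ref{taylor}, the Taylor coefficients of $\Phi$ at $0$
of order less than $p$ are at most $N^{Cp}$. This is less than $2^{-p}\mathsf B$, since
$\lambda\ge\theta$. Bounding the remaining coefficients by Cauchy's inequality, we find
$$|\Phi(u)|\le2^{2-p}\,\mathsf B\qquad\text{when }|u|\le\eta/2 .$$

Remove this disc from the cylinder $\{|\operatorname{Im}u|\le\eta\}/2\pi\ZZ$. The harmonic
function equal to $1$ on the boundary of the disc, and to $0$ on the two boundary circles
of the cylinder, is bounded below at real points by some $\kappa>0$ depending only on
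$\eta$. The maximum principle for $\log|\Phi|$ gives
$|\Phi(u)|\le2^{-\kappa(p-2)}\,\mathsf B$ for all real $u$.

Every coefficient of $L_N$ obeys the same bound. Hence
$$\exp(\lambda N^2)=|L_N|\le(4N^2+1)\,2^{-\kappa(p-2)}\exp(\lambda N^2+N^{1.95}),$$
which is false for large $N$. This proves $W(d)=o(d^2)$.

Now let $\theta>0$ be arbitrary. By what we have just shown, the hypothesis of
Proposition \ref{prop2} holds with $\lambda=\theta$ for all large $N$. Taking
$N=\lceil\sqrt{20n}\,\rceil$ in its first part, we get $|\Omega_\mu(n)|\le\exp(21\theta n)$ for
large $n$. So $h_\mu$ converges on the unit disc. This proves the Proposition, and
completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
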